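\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools,bm,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\X{\mathcal{X}}
\newcommand\Ty{\mathcal{T}}
\newcommand\rsc{\rho_{\mathrm{sc}}}
\newcommand\GOE{\mathrm{GOE}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Nodal Count and the Semicircle Law]{Nodal Count and the Semicircle Law on Every Regular Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Put independent Gaussian weights on a connected $d$-regular graph with $n$ vertices and first Betti number $\beta$. We prove that as $d\to\infty$, with probability at least $1-e^{-cn}$, every eigenvector whose eigenvalue $\lambda$ is away from the center and the edges of the spectrum has nodal surplus $\beta/2+(\lambda+o(1))\,n\sqrt{d/(2\pi^3)}$. Nothing further is assumed about the graph or its size. The distribution of the nodal surplus therefore converges to the semicircle law along every sequence of connected regular graphs of growing degree, and the Gaussian law conjectured by Alon and Goresky fails along all of them. This was known for the complete graph, by rotation invariance.

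The main step is a form of Berry's random wave conjecture for arbitrary regular graphs. Around almost every vertex, each of these eigenvectors is a Gaussian sample multiplied by a slowly varying envelope. This holds even when the eigenvector is localized and almost all of its entries are exponentially small.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Consider a simple connected graph $G$ with vertex set $[n]$, edge set $E$ and first Betti number $\beta=|E|-n+1$. Write $\mathcal S(G)$ for the space of real symmetric matrices whose off-diagonal entries vanish outside $E$. Lebesgue-almost every $A\in\mathcal S(G)$ has simple eigenvalues $\lambda_1<\dots<\lambda_n$ and eigenvectors $\bm\varphi_1,\dots,\bm\varphi_n$ without zero entries; see \cite[Section 1]{AU}. The \emph{nodal count} and the \emph{nodal surplus} of such a matrix are
\[
\nu_k=\big|\{(ij)\in E: A_{ij}\bm\varphi_k(i)\bm\varphi_k(j)>0\}\big|,\qquad \sigma_k=\nu_k-(k-1).
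\]
The surplus vanishes on trees \cite{Fiedler} and only on trees \cite{Band}, and it always lies between $0$ and $\beta$ \cite{Berkolaiko}. The basic statistical question is how $\sigma_k$ is distributed in this range as $k$ varies, and whether the answer is universal.

For metric graphs, Alon, Band and Berkolaiko conjectured a Gaussian law with mean $\beta/2$ and variance of order $\beta$ \cite{ABB}. Alon and Goresky made the same conjecture for a generic matrix on any graph, averaged over the signs of its off-diagonal entries \cite{AG}, and proved it when the cycles of the graph are disjoint \cite{AG2}. Alon and Urschel showed that some randomness or typicality is needed: the mean surplus of a single matrix can be as small as $\beta/n$ \cite{AU}. Alon, Mikulincer and Urschel then disproved the Alon--Goresky conjecture by finding a semicircle law for the Gaussian orthogonal ensemble \cite{AMU}. Their argument uses that the eigenvectors are Haar distributed, so it is confined to the complete graph. It leaves open whether the semicircle is a peculiarity of that graph.

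We prove that the semicircle is the universal law for regular graphs of large degree, in the following ensemble.

\begin{definition}
Let $G$ be $d$-regular and put $D=d+1$. A matrix $A\in\mathcal S(G)$ has law $\GOE(G)$ if its entries on and above the diagonal are independent centered Gaussians, with variance $1/D$ on the edges and $2/D$ on the diagonal.
\end{definition}

The complete graph gives the usual GOE, and powers of cycles and tori give random band matrices. Let $\rsc$ be the semicircle law on $[-2,2]$, let $W_2$ be the quadratic Wasserstein distance, and put $I_\kappa=\{\lambda:\kappa\le|\lambda|\le2-\kappa\}$.

\begin{theorem}\label{thm:main}
For all $\kappa,\epsilon>0$ there are $d_0,c>0$ with the following property. Let $G$ be any connected $d$-regular graph with $d\ge d_0$, and let $A\sim\GOE(G)$. With probability at least $1-e^{-cn}$,
\[
\left|\sigma_k-\frac\beta2-\frac{n\sqrt d}{\sqrt{2\pi^3}}\,\lambda_k\right|\le\epsilon\, n\sqrt d
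\qquad\text{for every $k$ with }\lambda_k\in I_\kappa .
\]
\end{theorem}

\begin{corollary}[universality of the semicircle]\label{cor:sc}
For every $\epsilon>0$ there are $d_0,c>0$ such that, for $G$ and $A$ as above, with probability at least $1-e^{-cn}$ the empirical distribution of
\[
y_k=\frac{\sqrt{2\pi^3}}{n\sqrt d}\Big(\sigma_k-\frac\beta2\Big),\qquad k\in[n],
\]
is within $\epsilon$ of $\rsc$ in $W_2$. The same holds for this distribution averaged over all $2^{|E|}$ signings of $A$.
\end{corollary}

\begin{remark}[mean and variance]
The mean surplus is thus $\beta/2+o(n\sqrt d)$, so the extreme behavior found in \cite{AU} is exponentially unlikely on every regular graph of large degree. The variance is $(1+o(1))\,n\beta/\pi^3$, larger than the conjectured order by a factor of $n$. Since $\GOE(G)$ has a density, no choice of a generic set of matrices rescues the Alon--Goresky conjecture along any sequence of connected regular graphs with $d\to\infty$.
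\end{remark}

Theorem \ref{thm:main} allows $n$ to be arbitrarily large compared with $d$, and the eigenvectors may then be localized, as they are for one-dimensional band matrices \cite{Schenker}. The nodal count gives every edge the same weight, however small the eigenvector is there. So we have to describe the eigenvector in its tails, which is the content of our second main result.

Let $N[i]$ consist of $i$ and its neighbors. For a vector $x$ without zero entries, define its \emph{envelope} $v$ and its \emph{local distributions} $L_i$ by
\begin{equation}\label{eq:env}
v_i=\frac1D\sum_{j\in N[i]}x_j^2,\qquad L_i=\frac1D\sum_{j\in N[i]}\delta_{x_j/\sqrt{v_i}} .
\end{equation}
We call the vertex $i$ \emph{$\epsilon$-normal} if $W_2(L_i,\mathcal N(0,1))\le\epsilon$.

\begin{theorem}\label{thm:berry}
For all $\kappa,\epsilon>0$ there are $d_0,c>0$ such that, for $G$ and $A$ as above, with probability at least $1-e^{-cn}$ every eigenvector with eigenvalue in $I_\kappa$ has the following properties:
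\begin{enumerate}
\item all but $\epsilon n$ vertices are $\epsilon$-normal;
\item all but $\epsilon nd$ edges $(ij)$ satisfy $|\log(v_i/v_j)|\le\epsilon$.
\end{enumerate}
\end{theorem}

This is a version of Berry's conjecture \cite{Berry} for the values of an eigenvector. The slowly varying envelope cannot be omitted when there is localization. On an expander it can.

\begin{corollary}\label{cor:exp}
Fix $\alpha>0$ and suppose that every set of $s\le n/2$ vertices has at least $\alpha ds$ outgoing edges. Then, with $d_0$ and $c$ also depending on $\alpha$, we may add to Theorem \ref{thm:berry} that a multiple of the eigenvector has entries whose empirical distribution is within $\epsilon$ of $\mathcal N(0,1)$ in the bounded Lipschitz distance.
\end{corollary}

\subsection*{Discussion: earlier work, method and scope}
Gaussian eigenvector entries are known for generalized Wigner matrices \cite{BY}, and eigenvectors of one-dimensional Gaussian band matrices are studied in \cite{GR}. For random graphs of fixed degree, Backhausz and Szegedy used entropy inequalities to show that almost eigenvectors are Gaussian waves \cite{BS}; see also \cite{HHY,DM}. In those works either the geometry is specific or the graph is itself random. Here it is deterministic and arbitrary, and we use no local law or delocalization estimate.

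We count eigenvectors by the Kac--Rice formula, in the spirit of \cite{Fyodorov} and of landscape complexity \cite{BBM}. Three observations make the count tractable.
\begin{enumerate}
\item The Kac--Rice density at $\lambda=0$ is essentially a product of one scale-invariant factor for each neighborhood. Finner's inequality \cite{Finner} bounds its integral sharply on every regular graph. This plays the role of the entropy inequalities in \cite{BS}.
\item The logarithm of the density is affine in $\lambda^2$, and so is the logarithmic potential of $\rsc$ on $[-2,2]$. H\"older's inequality therefore reduces the problem to $\lambda=0$ and $|\lambda|=2$.
\item Just outside the spectrum, the integral of the density is controlled by an inverse determinant.
\end{enumerate}

We do not treat non-Gaussian weights, irregular graphs, or fluctuations below the scale $n\sqrt d$, and we prove nothing about the metric graph conjecture of \cite{ABB}. Section \ref{sec:prelim} sets up the first moment. Theorem \ref{thm:berry} is proved in Section \ref{sec:shape}, and Theorem \ref{thm:main} in Section \ref{sec:nodal}.

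\section{Preliminary Results: the spectrum, the Kac--Rice formula, and pinning}\label{sec:prelim}

From now on $G$ is connected and $d$-regular, $d$ is large, and $A\sim\GOE(G)$. Put $S_{ij}=1/D$ for $j\in N[i]$ and $S_{ij}=0$ otherwise, so that $S$ is symmetric and stochastic. We write $o(1)$ for a quantity that tends to $0$ as $d\to\infty$, uniformly in $G$, with all other parameters fixed, and $o(n)$ for $o(1)n$. Since $n\ge D$, we have $\log n=o(n)$.

We use Gaussian concentration in the form $\E e^{t(F-\E F)}\le e^{t^2K^2/2}$ for a $K$-Lipschitz function $F$ of a standard Gaussian vector \cite[Theorem 5.5]{BLM}. The matrix $A$ is a linear image of such a vector $g$, with $\|A\|_{\mathrm{HS}}=\sqrt{2/D}\,|g|$. By the Hoffman--Wielandt inequality, the ordered spectrum of $A$, or of any principal submatrix, is a $\sqrt{2/D}$-Lipschitz function of $g$.

\subsection{The spectrum}
Let $\rho_A$ be the empirical spectral distribution. For an eigenvalue $\lambda$, let $\det'(A-\lambda)$ be the product of the other $n-1$ eigenvalues of $A-\lambda$.

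\begin{lemma}\label{lm:spec}
\begin{enumerate}
\item For every $p\ge1$ we have $\E\tr A^{2p}\le n\big(4^p+(4p)^p/D\big)$. Also $\E W_2(\rho_A,\rsc)=o(1)$.
\item Fix $\delta>0$. Let $\Ty_\delta$ be the event that $W_2(\rho_A,\rsc)\le\delta$ and
\[
|{\det}'(A-\lambda)|\le e^{n(\lambda^2/4-1/2+\delta)}\quad\text{for every eigenvalue }\lambda\in[-2,2].
\]
Then $\P(\Ty_\delta)\ge1-e^{-n}$ for large $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\E A_{ab}A_{ce}=S_{ab}(\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc})$. Wick's formula therefore writes $\E\tr A^{2p}$ as a sum over at most $(4p)^p$ gluings of the sides of a $2p$-gon. Each gluing gives a connected multigraph with $p$ edges. It contributes the sum, over labelings of its vertices by $[n]$, of the product of $S$ along its edges. A tree contributes exactly $n$, and the number of tree gluings is the $p$th Catalan number. Any other gluing contributes at most $n/D$, as we see by summing along a spanning tree and bounding the remaining factors by $1/D$. This proves the moment bound. Odd moments vanish, so the moments of $\E\rho_A$ converge to those of $\rsc$. Integrals of Lipschitz functions against $\rho_A$ have variance $O(1/(nD))$, and the expected fourth moment is bounded. Hence $\E W_2(\rho_A,\rsc)=o(1)$.

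The function $W_2(\rho_A,\rsc)$ is $\sqrt{2/(nD)}$-Lipschitz in $g$. So it is less than any fixed positive number with probability at least $1-e^{-n}$. For $0<b<1$ put $f(t)=\log\max(|t-\lambda|,b)$. Then
\[
\log|{\det}'(A-\lambda)|\le n\int f\,d\rsc+\frac nb\,W_2(\rho_A,\rsc)+\log\frac1b .
\]
As $b\to0$, the integral tends to $\int\log|t-\lambda|\,d\rsc(t)=\lambda^2/4-1/2$, uniformly on $[-2,2]$. This proves (2).
\end{proof}

\subsection{The Kac--Rice formula}
Normalize eigenvectors to lie in
\[
\X=\{x\in\R^n: x_1=1,\ x_i\ne0\text{ for all }i\},\qquad dx=dx_2\cdots dx_n .
\]
For $x\in\X$, the Gaussian vector $Ax$ has covariance $C=\diag(v)+(S_{ij}x_ix_j)_{i,j}$. Thus
\begin{equation}\label{eq:form}
\xi^TC\xi=\frac12\sum_{i,j}S_{ij}(\xi_ix_j+\xi_jx_i)^2\le2\sum_i\xi_i^2v_i ,
\end{equation}
and the terms with $i=j$ show that $C$ is positive definite. Define
\[
Q=x^TC^{-1}x,\qquad z_i=\frac{x_i}{\sqrt{v_i}},\qquad Z=\frac1n\sum_iz_i^2 .
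\]
By \eqref{eq:form},
\begin{equation}\label{eq:QZ}
Q\ge nZ/2 .
\end{equation}
The density of $Ax$ at the point $\lambda x$ is
\[
p_\lambda(x)=(2\pi)^{-n/2}(\det C)^{-1/2}e^{-\lambda^2Q/2}.
\]

\begin{lemma}\label{lm:KR}
For every Borel function $F\ge0$,
\[
\E\sum_kF(A,\bm\varphi_k,\lambda_k)=\int_\R\int_\X p_\lambda(x)\,\E\big[\,|{\det}'(A-\lambda)|\,F(A,x,\lambda)\,\big|\,Ax=\lambda x\big]\,dx\,d\lambda .
\]
\end{lemma}

\begin{proof}
Fix the off-diagonal entries. Map $(x,\lambda)\in\X\times\R$ to the unique diagonal $a\in\R^n$ for which $Ax=\lambda x$. The preimages of $a$ are the eigenpairs with eigenvector in $\X$. Differentiation gives $x_i\,da_i=x_i\,d\lambda-((A-\lambda)dx)_i$. The adjugate of $A-\lambda$ is $\det'(A-\lambda)\,xx^T/|x|^2$ and $x_1=1$, so the Jacobian has absolute value $|\det'(A-\lambda)|/\prod_i|x_i|$. The density of the diagonal at $a$, divided by $\prod_i|x_i|$, is the conditional density of $Ax$ at $\lambda x$. Apply the area formula and average over the off-diagonal entries.
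\end{proof}

We next replace $\det C$ by $\prod_iv_i$.

\begin{lemma}\label{lm:det}
Uniformly in $x\in\X$,
\[
-o(n)(1+Z)\le\log\det C-\sum_i\log v_i\le nZ/D .
\]
\end{lemma}

\begin{proof}
The upper bound is Hadamard's inequality, since $C_{ii}=v_i(1+z_i^2/D)$.

For the lower bound, let $\prec$ order the vertices by increasing $x_i^2$. Then $\det C=\prod_iw_i$, where $w_i$ is the variance of $(Ax)_i$ given all $(Ax)_j$ with $j\prec i$. Conditioning also on the entries $A_{jl}$ with $j,l\prec i$ can only lower this variance. The remaining information consists of the sums $\sum_{l\succeq i}A_{jl}x_l$ for $j\prec i$, which involve disjoint sets of entries. Hence
\[
w_i\ge\sum_{l\succeq i}S_{il}x_l^2+\sum_{j\prec i}S_{ij}x_j^2(1-r_{ij}),
\qquad r_{ij}=x_i^2\Big/\sum_{l\in N[j],\ l\succeq i}x_l^2 ,
\]
where $r_{ij}$ is defined for the neighbors $j\prec i$ of $i$. The first sum contains the largest $x_l^2$ with $l\in N[i]$, so $w_i\ge v_i/D$. With $R_i=\sum_jr_{ij}$, we also have $w_i\ge v_i(1-z_i^2R_i/D)$. Use the second bound when $z_i^2R_i/D\le1/2$ and the first otherwise. This gives
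\[
\log(v_i/w_i)\le2\log D\,\sqrt{z_i^2R_i/D}.
\]
If $i$ is the $s$th largest neighbor of $j$, then $r_{ij}\le1/s$. So $\sum_iR_i\le n(1+\log D)$. By Cauchy--Schwarz, $\sum_i\log(v_i/w_i)\le o(n)\sqrt Z$.
\end{proof}

Define a measure on $\X$ by
\[
dm=\omega(x)\,dx,\qquad\omega(x)=(2\pi e)^{-n/2}\prod_iv_i^{-1/2}.
\]
Lemmas \ref{lm:spec}--\ref{lm:det} and \eqref{eq:QZ} give our first moment bound. For Borel sets $\mathcal B$ of triples,
\begin{multline}\label{eq:first}
\P\big(\Ty_\delta\text{ holds, and }(A,\bm\varphi_k,\lambda_k)\in\mathcal B\text{ for some }\lambda_k\in I_\kappa\big)\\
\le\int_{I_\kappa}\int_\X e^{\delta n+o(1)(n+Q)-\frac{\lambda^2}2(Q-\frac n2)}\;\P\big((A,x,\lambda)\in\mathcal B\,\big|\,Ax=\lambda x\big)\,dm\,d\lambda .
\end{multline}

\subsection{Pinning}
The entries of $x$ may range over many scales. We deal with this by fixing $x$ on a sparse set of vertices. Let
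\[
J_i=\log v_i-\sum_jS_{ij}\log x_j^2\ge0,\qquad J=\sum_iJ_i,\qquad\Omega=\{x\in\X:J\le n\log^2D\}.
\]
Since $S$ is doubly stochastic,
\begin{equation}\label{eq:omega}
\omega(x)=(2\pi e)^{-n/2}\,e^{-J/2}\prod_i|x_i|^{-1}.
\end{equation}
We call $T\subset[n]$ \emph{small} if $1\in T$ and $|T|\le n/\log^2D$.

\begin{lemma}\label{lm:pin}
\begin{enumerate}
\item $m(\X\setminus\Omega)\le\exp(-\frac15n\log^2D)$.
\item Let $f\ge0$, and for each small $T$ let $B_T\subset\Omega$ be a Borel set. Suppose that for every small $T$ and every value of $x_T$,
\[
\int\bm1_{B_T}f\,dx_{T^c}\le K\prod_{j\in T}|x_j|^{-1}.
\]
Then the integral of $f$ over $\bigcup_TB_T$ is at most $Ke^{o(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The average of $\log(x_j^2/v_i)$ over $j\in N[i]$ is $-J_i$. The average of its positive part is at most $1/e$, because $\log t\le t/e$. Thus
\begin{equation}\label{eq:osc}
\sum_jS_{ij}\,|\log(x_j^2/v_i)|\le J_i+1 .
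\end{equation}
Put $\ell_i=\log x_i^2$, so that $dx_i/|x_i|$ pushes forward to $d\ell_i$. Fix a spanning tree rooted at $1$, and let $i'$ be the parent of $i$. Both $i$ and $i'$ lie in $N[i]$, so \eqref{eq:osc} gives
\[
\sum_{i\ge2}|\ell_i-\ell_{i'}|\le D(J+n).
\]
Therefore $\int e^{-J/4}\,d\ell_2\cdots d\ell_n\le e^{n/4}(8D)^n$. Part (1) follows from \eqref{eq:omega}.

On $\Omega$ the sum over the tree is at most $nD^2$. List $T$ in depth-first order. The consecutive differences of $\ell$ along this list then have total absolute value at most $2nD^2$. So the projection of $\Omega$ to the coordinates $T\setminus\{1\}$ lies in a set of $\prod_j dx_j/|x_j|$-measure at most
\[
\frac{(4nD^2)^{|T|-1}}{(|T|-1)!}\le\big(4eD^2\log^2D\big)^{n/\log^2D}=e^{o(n)} .
\]
There are $e^{o(n)}$ small sets, and (2) follows.
\end{proof}

To show that suitable small sets exist, we use a random set $T_0$ that contains each vertex independently with probability $D^{-1/2}$.

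\section{The Shape of an Eigenvector}\label{sec:shape}

We first describe the vectors that are typical for $m$, which governs the center of the spectrum. We then prove a bound at the edge, and interpolate.

\subsection{The center: Finner's inequality}
We use the following result \cite{Finner}. Consider a finite product of $\sigma$-finite measure spaces and sets of coordinates $N_1,\dots,N_n$, such that each coordinate belongs to exactly $D$ of the sets. If $f_i\ge0$ depends only on the coordinates in $N_i$, then
\begin{equation}\label{eq:finner}
\int\prod_if_i^{1/D}\le\prod_i\Big(\int f_i\Big)^{1/D},
\end{equation}
where the $i$th integral on the right is over the coordinates in $N_i$.

\begin{lemma}\label{lm:star}
Let $T$ be a small set that meets every $N[i]$, and fix $x_T$. There are probability measures $P_i$ on the coordinates $N[i]\setminus T$ with the following properties.
\begin{enumerate}
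\item Under $P_i$, the vector $(x_j/\sqrt{v_i})_{j\in N[i]\setminus T}$ has the law of $(\sqrt D\,g_j/|g|)_{j\in N[i]\setminus T}$, where $g$ is a standard Gaussian vector in $\R^{N[i]}$.
\item If $a\ge0$, and $E_i$ are events with $P_i(E_i)\le e^{-aD}$, then
\[
\int\exp\Big(a\sum_i\bm1_{E_i}\Big)\,\omega(x)\,dx_{T^c}\le(2D)^{n/D}\prod_{j\in T}|x_j|^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f_i=v_i^{-D/2}\prod_{j\in N[i]}|x_j|$, so that $\prod_if_i^{1/D}=e^{-J/2}$. Let $s=|T\cap N[i]|\ge1$ and $r^2=\sum_{j\in T\cap N[i]}x_j^2$. Integrating against the measures $dx_j/|x_j|$ for $j\in N[i]\setminus T$ gives
\begin{align*}
\int f_i&=D^{D/2}\prod_{j\in T\cap N[i]}|x_j|\int_{\R^{D-s}}\frac{d\xi}{(r^2+|\xi|^2)^{D/2}}\\
&=D^{D/2}\prod_{j\in T\cap N[i]}\frac{|x_j|}r\cdot\frac{\pi^{(D-s)/2}\,\Gamma(s/2)}{\Gamma(D/2)}
\le\frac{(\pi D)^{D/2}}{\Gamma(D/2)}\le D\,(2\pi e)^{D/2}.
\end{align*}
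Here we used $\prod_j(|x_j|/r)\le s^{-s/2}$, the bound $\Gamma(s/2)\le(\pi s)^{s/2}$, and Stirling's formula.

Let $P_i$ have density proportional to $(r^2+|\xi|^2)^{-D/2}$. This is the multivariate Student law of $rg'/|g''|$, where $g'$ and $g''$ are the parts of $g$ outside and inside $T$. Then $v_i=r^2|g|^2/(D|g''|^2)$, which gives (1). Multiplying $f_i$ by $\exp(aD\bm1_{E_i})$ at most doubles its integral. So (2) follows from \eqref{eq:finner} and \eqref{eq:omega}.
\end{proof}

We measure the roughness of the envelope by
\[
\Delta=\frac1n\sum_{i,j}S_{ij}\,h(v_i/v_j),\qquad h(t)=\min\Big\{1,\frac{(t-1)^2}{2t}\Big\}.
\]

\begin{proposition}\label{prop:center}
We have $m(\Omega)\le e^{o(n)}$. For every $\gamma>0$ there is $c>0$ such that, for large $d$, all $x\in\Omega$ outside a set of $m$-measure at most $e^{-cn}$ satisfy:
\begin{enumerate}[(i)]
\item all but $\gamma n$ vertices are $\gamma$-normal;
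\item $Z\ge1+\Delta-\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T_*$ consist of $T_0$, the vertex $1$, and all $i$ with $N[i]\cap T_0=\emptyset$. It meets every $N[i]$, and its expected size is at most $1+n(D^{-1/2}+e^{-\sqrt D})$. So it is small with probability $1-o(1)$. In this proof, $T$ always denotes a small set that meets every $N[i]$. One such $T$, together with Lemma \ref{lm:star} for $a=0$ and Lemma \ref{lm:pin}, gives $m(\Omega)\le e^{o(n)}$.

Call $i$ \emph{crowded} if $|T\cap N[i]|>D/\log D$. At most $n/\log D$ vertices are crowded, and for them we always take $E_i=\emptyset$.

\emph{Proof of (i).} Fix one $T$. For uncrowded $i$, let $E_i$ be the event that $i$ is not $\gamma$-normal. Under $P_i$, the vector $(x_j/\sqrt{v_i})_{j\in N[i]}$ agrees with $\sqrt D\,g/|g|$ outside $T$, and the two vectors have the same norm. Let $L_g$ be the empirical distribution of the entries of $g$, and let $g''$ be the part of $g$ inside $T$. Then
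\[
W_2(L_i,\mathcal N(0,1))\le\frac{2|g''|}{|g|}+\Big|1-\frac{|g|}{\sqrt D}\Big|+W_2(L_g,\mathcal N(0,1)).
\]
The last two terms and $|g''|/\sqrt D$ are $D^{-1/2}$-Lipschitz functions of $g$ with mean $o(1)$. Hence $P_i(E_i)\le e^{-aD}$ for some $a=a(\gamma)>0$. If (i) fails, then at least $\gamma n/2$ of the $E_i$ occur. By Lemmas \ref{lm:star} and \ref{lm:pin}, the set of such $x\in\Omega$ has measure at most $e^{-a\gamma n/2+o(n)}$.

\emph{Proof of (ii).} We may assume $\gamma<1$, and it suffices to prove (ii) with $63\gamma$ in place of $\gamma$. For a standard normal variable $\zeta$, let $\theta$ be the median of $\zeta^2$. Choose $K\ge1$ with $\E\min(\zeta^2,K)\ge1-\gamma$, and put $\eta=\gamma/K$.

Given $T$, let $\hat v_i$ be the lower median of $(x_j^2)_{j\in T\cap N[i]}$. It depends only on $x_T$. Call $T$ \emph{accurate} for $x$ if
\begin{equation}\label{eq:acc}
|\log(\hat v_i/\theta v_i)|\le\eta
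\end{equation}
for all but $2\eta n$ vertices $i$.

Choose $\gamma'\le\eta$ so small that, at a $\gamma'$-normal vertex $i$, the proportions of $j\in N[i]$ with $x_j^2\le e^{-\eta}\theta v_i$ and with $x_j^2\ge e^{\eta}\theta v_i$ are both bounded away from $1/2$ from below. With probability at least $1-De^{-\sqrt D}$, the sets $T_*\cap N[i]$ and $T_0\cap N[i]$ differ at most by the vertex $1$. By the law of large numbers, $T_*$ satisfies \eqref{eq:acc} at a $\gamma'$-normal vertex with probability $1-o(1)$. So every $x$ that satisfies (i) with parameter $\gamma'$ has an accurate $T$. We discard the remaining $x\in\Omega$, which have exponentially small measure.

Put $\psi(t)=\min(t,4)$ and $b_{ij}=\psi(\hat v_j/\hat v_i)$. For uncrowded $j$, let $E_j$ be the event
\[
\sum_iS_{ij}b_{ij}\min(x_i^2/v_j,K)<\sum_iS_{ij}b_{ij}-10\gamma .
\]
The numbers $b_{ij}\in[0,4]$ are fixed once $x_T$ is fixed. In the representation of $P_j$ from Lemma \ref{lm:star}, the event $|g|^2\le(1+\gamma)D$ has probability $1-e^{-cD}$. On it, the left side is at least $(1-\gamma)\sum_{i\notin T}S_{ij}b_{ij}\min(g_i^2,K)$. This last quantity has mean at least $\sum_iS_{ij}b_{ij}-8\gamma-o(1)$. By Hoeffding's inequality, $P_j(E_j)\le e^{-aD}$ for some $a=a(\gamma)>0$. By Lemmas \ref{lm:star} and \ref{lm:pin}, we may discard another set of measure $e^{-a\gamma n+o(n)}$, after which fewer than $\gamma n$ of the $E_j$ occur for every $T$.

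Take a remaining $x$ and an accurate $T$. Accuracy gives
\[
\sum_{i,j}S_{ij}\,|\psi(v_j/v_i)-b_{ij}|\le24\eta n .
\]
Therefore
\begin{align*}
nZ=\sum_{i,j}S_{ij}\frac{v_j}{v_i}\frac{x_i^2}{v_j}
&\ge\sum_{i,j}S_{ij}b_{ij}\min(x_i^2/v_j,K)-24\gamma n\\
&\ge\sum_{i,j}S_{ij}b_{ij}-39\gamma n\\
&\ge\sum_{i,j}S_{ij}\psi(v_j/v_i)-63\gamma n .
\end{align*}
Finally, $\frac12(\psi(t)+\psi(1/t))\ge1+h(t)$. Since $S$ is symmetric, the last sum is at least $n(1+\Delta)$.
\end{proof}

\subsection{The edge: an inverse determinant}
A vector that is atypical for $m$ could still contribute to \eqref{eq:first} if it had $Q<n/2$. The next bound limits this gain. Let $\Omega_1=\Omega\cap\{Q\le n\}$.

\begin{proposition}\label{prop:edge}
We have $\displaystyle\int_{\Omega_1}e^{n-2Q}\,dm\le e^{o(n)}$.
\end{proposition}

\begin{proof}
Fix $0<a<1/2$ and put $\lambda=2+3a$. We will show that
\begin{equation}\label{eq:edge}
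\int_\Omega p_\lambda(x)\,dx\le e^{-n/2+o(n)} .
\end{equation}
On $\Omega_1$ we have $Z\le2$ by \eqref{eq:QZ}. So the upper bound in Lemma \ref{lm:det} gives
\[
e^{n-2Q}\,\omega(x)\le e^{n/2+(\lambda^2-4)n/2+n/D}\,p_\lambda(x).
\]
As $a$ can be taken arbitrarily small, \eqref{eq:edge} implies the proposition.

\emph{Step 1: choice of the pinned set.} Put $H=\exp(3\log^5D)$. For a small set $T$, define
\[
t_i=\sum_{j\in T}S_{ij}x_j^2,\qquad B_T=\{x\in\Omega:x_i^2\le Ht_i\text{ for all }i\notin T\}.
\]
We claim that the sets $B_T$ cover $\Omega$. Let $x\in\Omega$. All but $n/\log^3D$ vertices have $J_i\le\log^5D$. For such a vertex, \eqref{eq:osc} shows that at least half of the $j\in N[i]$ satisfy
\[
x_j^2\ge e^{-2J_i-2}v_i\ge e^{-2J_i-2}x_i^2/D\ge Dx_i^2/H .
\]
The set $T_0$ misses all of these $j$ with probability at most $e^{-\sqrt D/2}$. Add to $T_0$ the vertex $1$, the vertices with $J_i>\log^5D$, and the vertices for which this miss occurs. The resulting set $T$ has expected size less than $n/\log^2D$, and $x\in B_T$ whenever it is small. This proves the claim.

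\emph{Step 2: integration over the other coordinates.} Fix $T$ and $x_T$ with all $t_i>0$ for $i\notin T$; otherwise $B_T$ is empty. Let $A'$ be the principal submatrix of $A$ on $T^c$. Then
\[
(Ax)_{T^c}=A'x_{T^c}+\xi,
\]
where the $\xi_i$ are independent $\mathcal N(0,t_i)$ variables, independent of $A'$. The diagonal entries $A_{jj}$ with $j\in T$ do not appear here. They make the conditional density of $(Ax)_T$ at most $\prod_{j\in T}\sqrt D/|x_j|$, and $D^{|T|/2}=e^{o(n)}$.

Substitute $x_i=\sqrt{t_i}\,u_i$ for $i\notin T$, and put
\[
M=\diag(t)^{-1/2}(\lambda-A')\diag(t)^{1/2}.
\]
On $B_T$ we have $H^{-2}|u|^2\le n/H=o(n)$. Hence
\begin{align*}
\prod_{j\in T}|x_j|\int\bm1_{B_T}\,p_\lambda\,dx_{T^c}
&\le e^{o(n)}\,\E\int(2\pi)^{-|T^c|/2}\,e^{-\frac12|Mu|^2-\frac12H^{-2}|u|^2}\,du\\
&=e^{o(n)}\,\E\det(M^TM+H^{-2})^{-1/2}.
\end{align*}
The matrix $M^TM+H^{-2}$ is the average of $(M+\mathrm i/H)^*(M+\mathrm i/H)$ and its complex conjugate. The determinant is log-concave on positive semidefinite matrices, and $M$ is similar to $\lambda-A'$. Therefore
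\[
\det(M^TM+H^{-2})^{1/2}\ge|\det(M+\mathrm i/H)|=|\det(\lambda-A'+\mathrm i/H)| .
\]
The right side no longer depends on $x_T$. By Lemma \ref{lm:pin}, it remains to prove
\begin{equation}\label{eq:inv}
\E\,|\det(\lambda-A'+\mathrm i/H)|^{-1}\le e^{-n/2+o(n)} .
\end{equation}

\emph{Step 3: proof of \eqref{eq:inv}.} Let $f_0(t)=\log(\lambda-t)$ on $[-3,2+a]$, extended continuously by constants. Let $f_1$ be $0$ for $t\le2+a/2$, equal to $1$ for $t\ge2+a$, and linear in between. Then $f=f_0-(\log H)f_1$ satisfies $f(t)\le\log|\lambda-t+\mathrm i/H|$ for all real $t$. Its Lipschitz constant is $O(\log^5D)$. Gaussian concentration gives
\[
\E e^{-\tr f(A')}\le\exp\big(-\E\tr f(A')+O(n\log^{10}D/D)\big).
\]
The function $f_0$ is bounded, monotone and Lipschitz. By interlacing and Lemma \ref{lm:spec},
\[
\E\tr f_0(A')=n\int f_0\,d\rsc+o(n)\ge n\int\log(2-t)\,d\rsc(t)-o(n)=\frac n2-o(n).
\]
Interlacing and Lemma \ref{lm:spec} with $p=\lfloor\sqrt{\log D}\rfloor$ also give
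\[
\E\tr f_1(A')\le(2+a/2)^{-2p}\,\E\tr A^{2p}\le2n(1+a/4)^{-2p}=o(n)/\log H .
\]
So $\E\tr f(A')\ge n/2-o(n)$, which proves \eqref{eq:inv}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:berry}: interpolation}
Fix $\kappa\in(0,1)$. For $\lambda\in I_\kappa$, put $\vartheta=\lambda^2/4\le1-\kappa/2$. For $B\subset\Omega_1$, H\"older's inequality and Proposition \ref{prop:edge} give
\begin{equation}\label{eq:holder}
\int_Be^{-\frac{\lambda^2}2(Q-\frac n2)}\,dm=\int_B\big(e^{n-2Q}\big)^\vartheta\,dm\le e^{o(n)}\,m(B)^{1-\vartheta}.
\end{equation}

For $0<\gamma<1/2$, call $x$ \emph{$\gamma$-regular} if it lies in $\Omega$, satisfies (i) and (ii) of Proposition \ref{prop:center}, and has $Q\le(\frac12+\gamma)n$. By \eqref{eq:QZ}, a $\gamma$-regular vector satisfies
\begin{equation}\label{eq:reg}
Z\le2,\qquad\Delta\le3\gamma,\qquad Q-nZ/2\le2\gamma n .
\end{equation}

\begin{proposition}\label{prop:reg}
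There is $c=c(\kappa,\gamma)>0$ such that, for large $d$, with probability at least $1-e^{-cn}$ every eigenvector with eigenvalue in $I_\kappa$ is $\gamma$-regular.
\end{proposition}

\begin{proof}
Apply \eqref{eq:first} with $\delta\le1/2$, and split the irregular vectors into three sets.

On $\X\setminus\Omega$, the exponential in \eqref{eq:first} is at most $e^{2n}$, because $|\lambda|\ge\kappa$. Lemma \ref{lm:pin}(1) bounds this contribution by $e^{-n}$.

On $\Omega\cap\{Q>(\frac12+\gamma)n\}$, the exponential is at most $e^{\delta n+o(n)-\kappa^2\gamma n/4}$, and $m(\Omega)\le e^{o(n)}$.

The remaining irregular vectors form a set $B\subset\Omega_1$ with $m(B)\le e^{-c'n}$, by Proposition \ref{prop:center}. By \eqref{eq:holder}, they contribute at most $e^{\delta n+o(n)-c'\kappa n/2}$.

Choose $\delta$ smaller than $\kappa^2\gamma/8$ and $c'\kappa/4$, and recall that $\P(\Ty_\delta)\ge1-e^{-n}$.
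\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:berry}]
Take $\gamma\le\epsilon$. Part (1) is condition (i). By \eqref{eq:reg}, at most $3\gamma nD/h(e^\epsilon)$ edges have $|\log(v_i/v_j)|>\epsilon$. This gives (2) when $\gamma$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Apply Theorem \ref{thm:berry} with $\epsilon'=\alpha\epsilon^2$, assuming as we may that $\alpha,\epsilon\le1$. Let $\bar v$ be a median of the $v_i$. For $t$ uniform in $[0,\epsilon]$, the set $\{i:\log(v_i/\bar v)>t\}$ has at most $n/2$ vertices. The expected number of edges leaving it is at most $(\epsilon'+\epsilon'/\epsilon)nd$. By expansion, at most $2\epsilon n$ vertices have $\log(v_i/\bar v)>\epsilon$. The same holds for $\log(v_i/\bar v)<-\epsilon$.

The empirical distribution of $x/\sqrt{\bar v}$ is the average over $i$ of $L_i$ dilated by $\sqrt{v_i/\bar v}$. It is therefore within $O(\epsilon)$ of $\mathcal N(0,1)$ in the bounded Lipschitz distance.
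\end{proof}

\section{The Nodal Count}\label{sec:nodal}

Write $g_e=\sqrt D\,A_{ij}$ for an edge $e=(ij)$, and $s_i=\sgn x_i$ for the signs of an eigenvector $x=\bm\varphi_k$. Then
\begin{equation}\label{eq:nu}
\sigma_k-\frac\beta2=\frac12\sum_{e=(ij)}s_is_j\sgn(g_e)+\frac{n+1}2-k .
\end{equation}
The last two terms are $O(n)=o(n\sqrt d)$. We compute the sum by conditioning on $Ax=\lambda x$.

\subsection{The conditional mean}
Gaussian regression shows that $\bar A=\E[A\mid Ax=\lambda x]$ is given by
\[
\bar A_{ij}=\lambda S_{ij}(\mu_ix_j+\mu_jx_i),\qquad\mu=C^{-1}x .
\]

\begin{lemma}\label{lm:mean}
If $x$ is $\gamma$-regular and $|\lambda|\le2$, then $s^T\bar As=\frac2\pi\lambda n+O(\sqrt\gamma)\,n$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $\Lambda(\xi)=\sum_{i,j}S_{ij}s_is_j(\xi_ix_j+\xi_jx_i)$, so that $s^T\bar As=\lambda\Lambda(\mu)$. By Cauchy--Schwarz and \eqref{eq:form}, we have $\Lambda(\xi)^2\le2n\,\xi^TC\xi$. Let $\mu^0_i=x_i/(2v_i)$. By \eqref{eq:form} and \eqref{eq:reg},
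\[
(\mu-\mu^0)^TC(\mu-\mu^0)=Q-nZ+(\mu^0)^TC\mu^0\le Q-nZ/2\le2\gamma n .
\]
Thus $\Lambda(\mu)=\Lambda(\mu^0)+O(\sqrt\gamma)n$.

Next, $\Lambda(\mu^0)=\sum_i|z_i|a_i$, where $a_i=\int|t|\,dL_i(t)\in[0,1]$. At a $\gamma$-normal vertex, $|a_i-\sqrt{2/\pi}|\le\gamma$. Since $Z\le2$, Cauchy--Schwarz gives
\[
\Lambda(\mu^0)=\sqrt{2/\pi}\,\sum_i|z_i|+O(\sqrt\gamma)n .
\]
Finally, $|v_i^{-1/2}-v_j^{-1/2}|\le(v_i^{-1/2}+v_j^{-1/2})\,h(v_i/v_j)^{1/2}$. Hence
\[
\Big|\sum_i|z_i|-\sum_ja_j\Big|\le\sum_{i,j}S_{ij}|x_i|\,\big|v_i^{-1/2}-v_j^{-1/2}\big|\le n(\sqrt Z+1)\sqrt\Delta=O(\sqrt\gamma)n .
\]
Since $\sum_ja_j=\sqrt{2/\pi}\,n+O(\gamma)n$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $0<\epsilon<1/2$, and put $b=\epsilon^2/4$ and $\gamma=\epsilon^2$. It suffices to prove the theorem with error $O(\epsilon)n\sqrt d$.

\emph{Smoothing the sign.} Let $\Phi$ be the standard normal distribution function. Put
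\[
f(t)=2\Phi(t/b)-1,\qquad F(g,s)=\sum_{e=(ij)}s_is_jf(g_e).
\]
The variables $\sgn(g_e)-f(g_e)$ are independent, symmetric and bounded by $1$, with variance at most $b$. Apply Bernstein's inequality and take a union bound over the $2^n$ sign vectors. With probability at least $1-2^{n+1}e^{-2n}$,
\begin{equation}\label{eq:smooth}
\Big|\sum_{e=(ij)}s_is_j\sgn(g_e)-F(g,s)\Big|\le\epsilon n\sqrt D\qquad\text{for all }s\in\{\pm1\}^n .
\end{equation}

\emph{The conditional law.} Fix a $\gamma$-regular $x$ and $\lambda\in I_\kappa$. Let $g$ be the standard Gaussian vector that generates $A$, including its diagonal. Given $Ax=\lambda x$, it has the law of $\bar g+(I-\Pi)g'$. Here $g'$ is standard Gaussian, $\Pi$ is an orthogonal projection of rank $n$, and $|\bar g|^2=\lambda^2Q\le4n$. Thus
\begin{align*}
\E[f(g_e)\mid Ax=\lambda x]&=2\Phi\Big(\frac{\bar g_e}{\sqrt{1+b^2-\Pi_{ee}}}\Big)-1\\
&=\sqrt{\frac2{\pi(1+b^2)}}\;\bar g_e+O_b(\bar g_e^2+\Pi_{ee}).
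\end{align*}
The error terms sum to $O_b(n)=o(n\sqrt D)$. Moreover,
\[
\sum_{e=(ij)}s_is_j\bar g_e=\frac{\sqrt D}2\,(s^T\bar As-\tr\bar A),\qquad|\tr\bar A|\le\sqrt{2n/D}\,|\bar g|=o(n).
\]
By Lemma \ref{lm:mean},
\begin{equation}\label{eq:cmean}
\E[F\mid Ax=\lambda x]=\Big(\frac12\Big(\frac2\pi\Big)^{3/2}\lambda+O(\epsilon)\Big)\,n\sqrt D .
\end{equation}
The function $F$ is $\sqrt{nD}/b$-Lipschitz in $g$. So the conditional probability that it differs from its conditional mean by more than $\epsilon n\sqrt D$ is at most $2e^{-\epsilon^2b^2n/2}$.

\emph{The first moment.} Let $\mathcal B$ be the set of triples $(A,x,\lambda)$ for which $x$ is $\gamma$-regular and this deviation occurs. Regular vectors lie in $\Omega_1$, and $m(\Omega_1)\le e^{o(n)}$. By \eqref{eq:holder}, the right side of \eqref{eq:first} is at most $e^{\delta n+o(n)-\epsilon^2b^2n/2}$. Take $\delta=\epsilon^2b^2/4$.

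Together with Proposition \ref{prop:reg} and Lemma \ref{lm:spec}, this shows that with probability at least $1-e^{-cn}$, every eigenvector with eigenvalue in $I_\kappa$ is $\gamma$-regular and has $F$ within $\epsilon n\sqrt D$ of \eqref{eq:cmean}. The theorem now follows from \eqref{eq:nu} and \eqref{eq:smooth}, since $\frac14(2/\pi)^{3/2}=(2\pi^3)^{-1/2}$. \qed

\subsection{Proof of Corollary \ref{cor:sc}}
By Hoeffding's inequality and a union bound, with probability at least $1-2^{n+1}e^{-4n}$ the sum in \eqref{eq:nu} has absolute value at most $2n\sqrt D$ for every sign vector $s$. On this event all the $y_k$ are bounded by an absolute constant.

Fix $\kappa$ small, and then $\delta$ small. On $\Ty_\delta$, the indices with $\lambda_k\notin I_\kappa$ contribute arbitrarily little to $\frac1n\sum_k(1+\lambda_k^2)$, since $\rho_A$ is close to $\rsc$ in $W_2$. For all other indices, Theorem \ref{thm:main} makes $|y_k-\lambda_k|$ arbitrarily small. Hence $\frac1n\sum_k(y_k-\lambda_k)^2$ is arbitrarily small with probability at least $1-e^{-cn}$. This proves the first assertion.

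Given the diagonal of $A$ and the absolute values of its other entries, $A$ is a uniformly random signing. By Markov's inequality, with probability at least $1-e^{-cn/2}$, all but a proportion $e^{-cn/2}$ of the signings satisfy the first assertion. For the other signings, the bound $0\le\sigma_k\le\beta$ gives $y_k^2=O(d)=O(n)$. Since $W_2^2$ is convex under mixtures, these signings add $O(ne^{-cn/2})=o(1)$ to the squared distance. This proves the second assertion. \qed

\end{document}
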